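\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\newcommand\Nat{\mathbf{N}}
\newcommand\RCA{\mathsf{RCA}}
\newcommand\ACA{\mathsf{ACA}}
\newcommand\HT{\mathsf{HT}}
\newcommand\RT{\mathsf{RT}}
\newcommand\rHT{\lambda\mathsf{regHT}}
\newcommand\REG{\mathsf{regRT}}
\newcommand\RAN{\mathsf{RAN}}
\newcommand\PA{\mathsf{PA}}
\newcommand\FS{\mathrm{FS}}
\newcommand\W{\mathrm{W}}
\newcommand\sW{\mathrm{sW}}
\newcommand\ap{\mathsf{ap}}
\newcommand\res{{\upharpoonright}}

\title{Coding iterated jumps in regressive versions\\ of Hindman's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
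Carlucci and Mainardi proved that the Regressive Hindman's Theorem for sums of exactly $n\geq2$ terms, with apartness, codes the Turing jump. We determine its Weihrauch degree for $n=2,3,4$: it is equivalent to the Regressive Ramsey's Theorem for $n$-tuples, and to finding a set of PA degree over the $(n-1)$-th jump. The full principle, and already its restriction to sums of at most two terms with apartness, has a computable instance all of whose solutions have PA degree over $\emptyset'''$.

The method also improves the lower bounds for Hindman's Theorem itself. We obtain a computable $4$-colouring all of whose solutions compute $\emptyset''$, and a computable $2$-colouring with no $\Sigma^0_4$ solution.
\end{abstract}

\section{Introduction and motivation}

Hindman's Theorem $\HT$ \cite{Hin} provides, for each finite colouring of $\Nat$, an infinite set whose finite sums are monochromatic. Blass, Hirst and Simpson \cite{BHS} proved it in $\ACA_0^+$ and constructed a computable instance all of whose solutions compute $\emptyset'$. Liu and Patey \cite{LP} recently showed that no non-arithmetical set can be coded in this way, and they record the coding of $\emptyset'$ as the only known lower bound of this kind. In the arithmetical hierarchy the best lower bound is due to Liao \cite{Liao}, who found a computable instance with no $\Pi^0_3$ solution.

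Carlucci and Mainardi \cite{CM} introduced the Regressive Hindman's Theorem $\rHT$, an analogue of the Regressive Ramsey's Theorem $\REG^n$ of Kanamori and McAloon \cite{KM}. Their main result concerns its restriction $\rHT^{=n}[\ap]$ to sums of exactly $n\geq2$ terms from an apart set. This restriction is equivalent to $\ACA_0$, and
\begin{equation}\label{eq:CM}
\RAN\leq_\W\rHT^{=n}[\ap]\leq_\sW\REG^n,
\end{equation}
where $\RAN$ is the problem of finding the range of an injection \cite[Theorems 3 and 4]{CM}. The lower bound in \eqref{eq:CM} amounts to one Turing jump for every $n$, whereas the strength of $\REG^n$ grows with $n$ \cite{Mil}. Whether the second reduction can be reversed is left open in \cite{CM}.

Let $\PA^{(k)}$ be the problem of finding a set of PA degree over the $k$-th jump of a given set (Definition~\ref{def:PA}). We prove the following.
\begin{enumerate}
\item For $n=2,3,4$ we have $\rHT^{=n}[\ap]\equiv_\W\REG^n\equiv_\W\PA^{(n-1)}$. For all $n\geq4$ we have $\PA^{(3)}\leq_\W\rHT^{=n}[\ap]$ (Theorem~\ref{thm:main}).
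\item The lower bound $\PA^{(3)}$ also holds for sums of at most two terms with apartness, and for sums of at most four terms without it. Both numbers of terms are optimal (Theorem~\ref{thm:atmost} and Proposition~\ref{prop:trivial}).
\item Hindman's Theorem codes $\emptyset''$, already for apart sums of exactly four terms (Theorem~\ref{thm:HT}). It has a computable instance in two colours with no $\Sigma^0_4$ solution (Theorem~\ref{thm:sigma}).
\end{enumerate}
We do not determine the exact degree of $\rHT^{=n}[\ap]$ for $n\geq5$.

The difficulty in passing from tuples to sums is that a colouring of $a+b$ cannot see where the binary digits of $a$ end and those of $b$ begin. Our main tool, Lemma~\ref{lem:add}, gives a computable colouring that is additive, under a parity condition, up to a single term attached to that hidden position. The limit of this term can be any prescribed $\emptyset''$-computable two-valued function of the position where $a$ ends. The construction builds on the counting of gaps in \cite{BHS}.

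We use the standard reducibilities between problems. We write $\mathsf Q\leq_\W\mathsf P$ if there are Turing functionals $\Phi,\Psi$ such that $\Phi$ maps each instance $X$ of $\mathsf Q$ to an instance of $\mathsf P$, and $\Psi(X\oplus Y)$ solves $X$ whenever $Y$ solves $\Phi(X)$. We write $\leq_\sW$ if $\Psi$ needs only $Y$, and $\leq_{\mathrm c}$ if $\Phi$ may depend on $X$, and $\Psi$ on $X$ and $Y$.

\section{Regressive Ramsey's and Hindman's Theorems}

We identify a positive integer $s$ with the set of exponents in its binary expansion, and let $\lambda(s)$ and $\mu(s)$ be the least and the greatest exponent. We put $\lambda(0)=0$. We write $a\prec b$ if $\mu(a)<\lambda(b)$, in which case $a+b$ corresponds to $a\cup b$. A set $H\subseteq\Nat^+$ is \emph{apart} if it is linearly ordered by $\prec$.

The sets $\FS(H)$, $\FS^{=n}(H)$ and $\FS^{\leq n}(H)$ consist of the non-empty sums of finitely many, exactly $n$, and at most $n$ distinct elements of $H$. Such a family of sums is \emph{min-term-homogeneous} for a colouring if sums with the same least term have the same colour. This property passes to subsets of $H$. Every infinite $H$ computes an infinite apart $B$ with $\FS(B)\subseteq\FS(H)$; see \cite[Proposition 2]{CM}.

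\begin{definition}[Hindman-type principles]
A colouring $c:\Nat\to\Nat$ is $\lambda$-regressive if $c(s)<\max(\lambda(s),1)$ for all $s$. The problem $\rHT$ asks, given such a $c$, for an infinite $H\subseteq\Nat^+$ with $\FS(H)$ min-term-homogeneous. The problem $\HT_k$ asks, given $c:\Nat\to k$, for an infinite $H\subseteq\Nat^+$ with $\FS(H)$ monochromatic. A superscript $=n$ or $\leq n$ restricts the sums, and the suffix $[\ap]$ requires $H$ to be apart.
\end{definition}

\begin{definition}[Regressive Ramsey's Theorem]
A colouring $f$ of $n$-element subsets of $\Nat$ is regressive if $f(I)<\max(\min I,1)$ for all $I$. The problem $\REG^n$ asks, given a regressive $f:[\Nat]^n\to\Nat$, for an infinite set that is min-homogeneous, i.e., on which $f(I)$ depends only on $\min I$.
\end{definition}

As usual, $\RT^n_k$ is Ramsey's Theorem for $k$-colourings of $n$-tuples.

\begin{definition}\label{def:PA}
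The problem $\PA^{(k)}$ asks, given $X\subseteq\Nat$, for a function $P:\Nat\to2$ such that $P(e)=\Phi_e^{X^{(k)}}(e)$ whenever the right-hand side is defined and at most $1$.
\end{definition}

It is standard that a solution uniformly computes $X^{(k)}$ and, from an index, a member of any non-empty computably bounded $\Pi^0_1(X^{(k)})$ class. By the Low Basis Theorem \cite{JS}, some solution does not compute $X^{(k+1)}$.

The following upper bound is the uniform version of a theorem of Mileti \cite{Mil}. We include a proof to exhibit the uniformity.

\begin{proposition}\label{prop:upper}
For every $n\geq2$, $\REG^n\leq_\W\PA^{(n-1)}$.
\end{proposition}

\begin{proof}
We argue by induction on $n$, allowing a regressive $f$ on $[A]^n$ for any infinite $A$. Put $Y=f\oplus A$. Consider the functions $h$ on $[A]^{n-1}$ such that, for each finite $F\subseteq[A]^{n-1}$, there are arbitrarily large $j\in A$ with $f(I\cup\{j\})=h(I)$ for all $I\in F$. They are regressive and form a $\Pi^0_1(Y')$ class, which is non-empty by compactness.

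For $h$ in this class, $Y\oplus h$ computes, one element at a time, an infinite $A_1\subseteq A$ such that $f(I\cup\{j\})=h(I)$ whenever $I\in[A_1]^{n-1}$ and $\max I<j\in A_1$. If $n=2$, a solution to $\PA^{(1)}$ for $Y$ computes such an $h$, and $A_1$ is min-homogeneous. If $n>2$, the uniform Low Basis Theorem gives $h$ with $(Y'\oplus h)'\leq_{\mathrm T}Y''$. Hence $(Y\oplus h)^{(n-2)}\leq_{\mathrm T}Y^{(n-1)}$ uniformly, and the induction hypothesis applies to $h$ on $[A_1]^{n-1}$.
\end{proof}

One $\lambda$-regressive colouring can handle countably many $2$-colourings at once.

\begin{lemma}\label{lem:many}
From a sequence of colourings $c_y:\Nat^+\to2$, $y\in\Nat$, one can uniformly compute a $\lambda$-regressive $c$ with the following properties.
\begin{enumerate}
\item Let $H$ be apart and $H_y=\{h\in H:\lambda(h)\geq2^{y+2}\}$. If $\FS^{=n}(H)$ is min-term-homogeneous for $c$, then $\FS^{=n}(H_y)$ is min-term-homogeneous for $c_y$. The same holds for $\FS^{\leq n}$.
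\item Every solution to $\rHT^{\leq4}$ for $c$ uniformly computes an infinite apart subset of itself.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon(r)=\lfloor r/2\rfloor\bmod2$ and
\[
c(s)=\varepsilon(\lambda(s))+\sum_{y\,:\,2^{y+2}\leq\lambda(s)}2^{y+1}c_y(s).
\]
This colouring is $\lambda$-regressive. If $H$ is apart and $s\in\FS(H_y)$, then $c_y(s)$ is the binary digit of $c(s)$ in position $y+1$. This proves the first point.

For the second, suppose that a solution has infinitely many elements $h$ with $\lambda(h)=r$. Choose four of them with $h/2^r$ in the same class modulo $8$. Their sum $s$ has $\lambda(s)=r+2$. Since $\varepsilon(r+2)\neq\varepsilon(r)$, the colour of $s$ differs from that of its least term, a contradiction. So $\lambda$ is unbounded on the solution, and an apart subset can be found by search.
\end{proof}

\section{An almost additive colouring}\label{sec:add}

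Fix a set $X$. Let $K=X'$ and let $(K_t)_{t\in\Nat}$ be its standard increasing $X$-computable enumeration. We write $K\res i$ for the first $i$ bits of $K$.

\begin{definition}[Long gaps]
A gap of $s\in\Nat^+$ is a pair $(i,j)$ of consecutive exponents $i<j$ of $s$. It is long if $K_j\res i=K\res i$. For $t\geq j$, it is $t$-long if $K_j\res i=K_t\res i$. We let $\ell(s)$ be the number of long gaps of $s$, and $\ell^*(s)$ the number of its $\mu(s)$-long gaps.
\end{definition}

The function $\ell^*$ is $X$-computable. We will repeatedly use the following observation.
\begin{itemize}
\item[$(*)$] If $(i,j)$ is a long gap of $s$ and $t\geq j$, then $K_t\res i=K\res i$. Hence $(i,j)$ is $t$-long, and an earlier gap of $s$ is $t$-long if and only if it is long.
\end{itemize}

For $a\prec b$, we call the gap $(\mu(a),\lambda(b))$ of $a+b$ the \emph{junction}. We write $a\ll b$ if $a\prec b$ and the junction is long. For fixed $a$, this holds whenever $\lambda(b)$ is large enough. If $a\ll b$, then by $(*)$
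\begin{equation}\label{eq:count}
\ell(a+b)=\ell(a)+1+\ell(b),\qquad \ell^*(a+b)=\ell(a)+1+\ell^*(b).
\end{equation}

Call an infinite apart set $B$ \emph{regular} if $a\ll b$ for all $a\prec b$ in $B$, and $\ell$ has constant parity on $B$. Every infinite apart set has a regular subset. By \eqref{eq:count}, if $B$ is regular then $\ell(s)$ is odd for every sum $s$ of a positive even number of distinct elements of $B$.

Now let $\rho:\Nat\to2$ be $X''$-computable. There is a computable two-valued function $\gamma$ on pairs of a number and a binary string such that
\begin{equation}\label{eq:limit}
\lim_j g(i,j)=\rho(i),\qquad\text{where } g(i,j)=\gamma(i,K\res j).
\end{equation}
Indeed, by the Limit Lemma $\rho(i)=\lim_r\Gamma^K(i,r)$ for a functional $\Gamma$ with $\Gamma^K$ total. Let $\gamma(i,\sigma)$ be $\Gamma^\sigma(i,r)\bmod 2$ for the largest $r\leq|\sigma|$ for which this computation halts within $|\sigma|$ steps, and let it be $0$ if there is no such $r$.

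From now on, values of two-valued functions are added modulo $2$.

\begin{definition}\label{def:d}
The colouring $d:\Nat^+\to2$ associated with $\rho$ is defined by recursion. Number the $\mu(s)$-long gaps of $s$ in increasing order, starting from $1$. If there are fewer than two, let $d(s)=0$. Otherwise let $(i,j)$ be the last one with an even number, and let
\[
d(s)=d(s\cap[0,i])+\gamma(i,K_{\mu(s)}\res j).
\]
\end{definition}

The colouring $d$ is $X$-computable, uniformly in $X$ and in an index of $\rho$ relative to $X''$. Note that the recursive call judges the gaps of $s\cap[0,i]$ at stage $i$, not at stage $\mu(s)$. Its value is therefore unaffected by later enumerations into $K$.

\begin{lemma}\label{lem:add}
Suppose that $a\ll b$, that $\ell(a)$ is odd, and that $\ell(b)\geq1$. Then
\[
d(a+b)=d(a)+d(b)+g(\mu(a),\lambda(b)).
\]
\end{lemma}

\begin{proof}
We use induction on the number of exponents of $b$. Let $t=\mu(b)$. By $(*)$, the $t$-long gaps of $a+b$ are the long gaps of $a$, then the junction, and then the $t$-long gaps of $b$. The junction has the even number $\ell(a)+1$. Thus the number of a $t$-long gap of $b$ has the same parity in $b$ as in $a+b$.

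\emph{Case 1:} $\ell^*(b)<2$. Then $d(b)=0$, and the junction is the last even-numbered gap of $a+b$. Hence
\[
d(a+b)=d(a)+\gamma(\mu(a),K_t\res\lambda(b)).
\]
Since $b$ has a long gap, $(*)$ gives $K_t\res\lambda(b)=K\res\lambda(b)$, as required.

\emph{Case 2:} $\ell^*(b)\geq2$. Then $b$ and $a+b$ have the same last even-numbered gap $(i,j)$. With $b'=b\cap[0,i]$ and $v=\gamma(i,K_t\res j)$ we have
\[
d(a+b)=d(a+b')+v,\qquad d(b)=d(b')+v.
\]
Since $b$ has a long gap, its first $t$-long gap is long by $(*)$. That gap has number $1$, so it precedes $(i,j)$ and is a gap of $b'$. Thus $\ell(b')\geq1$. As $\lambda(b')=\lambda(b)$, the induction hypothesis for $b'$ completes the proof.
\end{proof}

\section{Restrictions of the Regressive Hindman's Theorem}

\subsection{Sums of exactly $n$ terms}

We first show that a solution can be used to evaluate limits.

\begin{proposition}\label{prop:limits}
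Let $n\geq2$ and $k=\min(n,4)-1$. Let $\rho_x:\Nat\to2$, $x\in\Nat$, be uniformly $X^{(k-1)}$-computable. There is an $X$-computable instance of $\rHT^{=n}[\ap]$ such that, for every solution $H$, the set $X\oplus H$ computes a function $m$ with
\[
\rho_x(m(x))=\lim_i\rho_x(i)\quad\text{whenever this limit exists.}
\]
Both computations are uniform.
\end{proposition}

\begin{proof}
In each case the instance is obtained by applying Lemma~\ref{lem:many} to a uniformly $X$-computable list of $2$-colourings. Let $H$ be a solution. For each colouring in the list we can compute a final segment of $H$ whose $n$-term sums are min-term-homogeneous for it. Given $x$, we will compute an infinite set $T=\{t_1\prec t_2\prec\cdots\}\subseteq H$ such that
\begin{equation}\label{eq:goal}
\rho_x(\mu(b))\text{ has the same value for all }b\in T\text{ with }t_{n-1}\prec b.
\end{equation}
Then $m(x)=\mu(t_n)$ is as required. Below, $b,b',b''$ range over $T$.

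\medskip
\emph{Case $n=2$.} List the colourings $s\mapsto\rho_x(\mu(s))$, and let $T$ be the final segment for the $x$-th one. Since $\mu(t_1+b)=\mu(b)$, we have \eqref{eq:goal}.

\medskip
\emph{Case $n=3$.} Write $\rho_x(i)=\lim_j f_x(i,j)$ with $f_x$ two-valued and uniformly $X$-computable. List the colourings $D_x$, where $D_x(s)$ is the sum of $f_x(i,j)$ over all gaps $(i,j)$ of $s$. Let $T$ be the final segment for $D_x$. From
\[
D_x(t_1+t_2+b)=D_x(t_1)+f_x(\mu(t_1),\lambda(t_2))+D_x(t_2+b)
\]
we see that $D_x(t_2+b)$ is independent of $b\succ t_2$. For $t_2\prec b\prec b'$, the colour
\[
D_x(t_2+b+b')=D_x(t_2+b)+f_x(\mu(b),\lambda(b'))+D_x(b')
\]
is also independent of $b$. Hence so is $f_x(\mu(b),\lambda(b'))$. Letting $b'$ tend to infinity gives \eqref{eq:goal}.

\medskip
\emph{Case $n\geq4$.} Let $g_x$ and $d_x$ be associated with $\rho_x$ as in Section~\ref{sec:add}. List the colourings
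\[
s\mapsto K_{\mu(s)}(x),\qquad s\mapsto\ell^*(s)\bmod2,\qquad s\mapsto d_x(u+s)\qquad(x,u\in\Nat).
\]

We begin by computing a regular subset of $H$. On the final segment for $s\mapsto K_{\mu(s)}(x)$, every $n$-term sum has colour $K(x)$, because its last term can be made arbitrarily large without changing the colour. Thus $X\oplus H$ computes $K$. Inside the final segment for $\ell^*\bmod2$ we can therefore compute a sequence $h_0\ll h_1\ll\cdots$. For members $a_1\prec\dots\prec a_n$ of this sequence, \eqref{eq:count} gives
\[
\ell^*(a_1+\dots+a_n)=\ell(a_1)+\dots+\ell(a_{n-1})+(n-1)+\ell^*(a_n).
\]
Take $a_1=h_0$ and compare two choices of $a_2$, using the same $a_3,\dots,a_n$ above both. This shows that $\ell(h_i)$ has the same parity for all $i\geq1$. So $B=\{h_1,h_2,\dots\}$ is regular.

Now fix $x$. Put $u=0$ if $n$ is even and $u=h_1$ if $n$ is odd. Compute a final segment $T$ of $B\setminus\{h_1\}$ whose $n$-term sums are min-term-homogeneous for $s\mapsto d_x(u+s)$. Call $p$ a \emph{stem} if it is the sum of $u$ and $n-3$ distinct elements of $T$. A stem is a sum of an odd number of elements of $B$. So, for $p\prec b\prec b'\prec b''$, both $\ell(p+b)$ and $\ell(b'+b'')$ are odd, and Lemma~\ref{lem:add} gives
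\begin{equation}\label{eq:stem}
d_x(p+b+b'+b'')=d_x(p+b)+d_x(b'+b'')+g_x(\mu(b),\lambda(b')).
\end{equation}
By min-term-homogeneity, the left-hand side depends only on $p$.

First apply \eqref{eq:stem} with $p=u+t_1+\dots+t_{n-3}$, $b=t_{n-2}$ and $b'=t_{n-1}$. It follows that $d_x(t_{n-1}+b'')$ is independent of $b''\succ t_{n-1}$.

Next let $q=u+\sum_{i=1}^{n-4}t_i$ and consider the stem $p=q+t_{n-1}$. We claim that $d_x(p+b)$ is independent of $b\succ t_{n-1}$. If $q=0$, we have just proved this. Otherwise $q$ is a sum of a positive even number of elements of $B$, and the claim follows from Lemma~\ref{lem:add}:
\[
d_x(p+b)=d_x(q)+d_x(t_{n-1}+b)+g_x(\mu(q),\lambda(t_{n-1})).
\]
For this stem, \eqref{eq:stem} now shows that $g_x(\mu(b),\lambda(b'))$ is independent of $b$, for $t_{n-1}\prec b\prec b'$. Letting $b'$ tend to infinity and using \eqref{eq:limit}, we obtain \eqref{eq:goal}.
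\end{proof}

\begin{theorem}\label{thm:main}
For $n=2,3,4$,
\[
\rHT^{=n}[\ap]\equiv_\W\REG^n\equiv_\W\PA^{(n-1)}.
\]
Moreover, $\PA^{(3)}\leq_\W\rHT^{=n}[\ap]$ for every $n\geq4$.
\end{theorem}

\begin{proof}
Let $k=\min(n,4)-1$. By \eqref{eq:CM} and Proposition~\ref{prop:upper}, it suffices to prove $\PA^{(k)}\leq_\W\rHT^{=n}[\ap]$.

Let $X$ be given. For $1\leq r\leq k$, define $\rho_{r,e}(i)$ by running $\Phi_e(e)$ for $i$ steps, with the stage-$i$ enumeration of $X^{(r)}$ from $X^{(r-1)}$ as oracle. Return the output if it is $0$ or $1$, and return $0$ in all other cases. The functions $\rho_{r,e}$ are uniformly $X^{(r-1)}$-computable, and $\lim_i\rho_{r,e}(i)=\Phi_e^{X^{(r)}}(e)$ whenever the latter is $0$ or $1$.

Apply Proposition~\ref{prop:limits} to all these functions together, and let $m$ be the function obtained from a solution. Then $P_r(e)=\rho_{r,e}(m(r,e))$ defines a solution to $\PA^{(r)}$ for $X$. It is uniformly computable from $m\oplus X^{(r-1)}$, and it uniformly computes $X^{(r)}$. Starting from $m\oplus X$, we can thus compute $P_1,\dots,P_k$ in turn.
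\end{proof}

\begin{corollary}
$\rHT^{=2}[\ap]<_\W\rHT^{=3}[\ap]<_\W\rHT^{=4}[\ap]$. Furthermore, $\RT^n_k\leq_{\mathrm c}\rHT^{=n}[\ap]$ for $n=2,3,4$ and all $k\geq1$.
\end{corollary}

\begin{proof}
The problems $\PA^{(r)}$ increase strictly with $r$, and $\RT^n_k\leq_{\mathrm c}\REG^n$ by \cite[Proposition 7]{CM}.
\end{proof}

\subsection{Sums of at most $n$ terms and the apartness condition}

Bompard, Liu and Patey \cite{BLP} showed that an iterated form of $\HT^{\leq2}$ implies $\HT$. The equivalence of $\rHT^{\leq2}[\ap]$ and $\rHT$ below is a regressive counterpart of their result.

\begin{theorem}\label{thm:atmost}
For all $n\geq2$ and $n'\geq4$,
\[
\PA^{(3)}\leq_\W\rHT^{\leq n}[\ap]\equiv_\W\rHT^{\leq n'}\equiv_\W\rHT.
\]
In particular, each of these three principles has a computable instance all of whose solutions have PA degree over $\emptyset'''$.
\end{theorem}

\begin{proof}
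The three principles, and also $\rHT^{=4}[\ap]$, reduce trivially to $\rHT[\ap]$. By Theorem~\ref{thm:main}, it is enough to reduce $\rHT[\ap]$ to $\rHT^{\leq2}[\ap]$ and to $\rHT^{\leq4}$.

Let $f$ be $\lambda$-regressive. For $u\in\Nat^+$ and $v\leq\lambda(u)$, let $c_{u,v}(s)=1$ if $f(u+s)=v$, and $c_{u,v}(s)=0$ otherwise. Apply Lemma~\ref{lem:many} to these colourings. From a solution to either restricted principle we obtain an infinite apart $H$ with $\FS^{\leq2}(H)$ min-term-homogeneous for the resulting $c$.

Compute $b_0\prec b_1\prec\cdots$ in $H$ so that $b_i$ belongs to the final segment for each of the finitely many $c_{u,v}$ with $u\in\FS(\{b_0,\dots,b_{i-1}\})$. For such $u$ and $j>i$, taking $v=f(u+b_i)$ gives
\[
f(u+b_i+b_j)=f(u+b_i).
\]
Deleting last terms one at a time, we see that a sum of two or more of the $b_i$ has the same colour as the sum of its first two terms. Hence $\{b_{2i}+b_{2i+1}:i\in\Nat\}$ is a solution to $\rHT[\ap]$ for $f$.
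\end{proof}

The restriction to sums of one term is trivial. The next proposition shows that the bound $n'\geq4$ is also optimal. It answers the first part of Question~3 of \cite{CM}, and it refutes the conjecture made there that the known lower bounds for $\HT^{=2}$ carry over to $\rHT^{=2}$ without apartness.

\begin{proposition}\label{prop:trivial}
$\RCA_0$ proves $\rHT^{\leq3}$, and proves $\rHT^{=n}$ whenever $4$ does not divide $n$.
\end{proposition}

\begin{proof}
Take $H=\{4j+1:j\in\Nat\}$. None of the relevant sums $s$ is divisible by $4$, so $\lambda(s)\leq1$. Every $\lambda$-regressive colouring therefore gives them colour $0$.
\end{proof}

\section{Lower bounds for Hindman's Theorem}

With finitely many colours Lemma~\ref{lem:many} is not available. Instead, we let the least exponent of a number select the colouring that is applied to it.

\begin{theorem}\label{thm:HT}
For every $X$ there is an $X$-computable instance of $\HT^{=4}_4[\ap]$ such that $X''\leq_{\mathrm T}X\oplus H$ for every solution $H$. Consequently, there is a computable $c:\Nat\to4$ such that every infinite $H$ with $\FS(H)$ monochromatic computes $\emptyset''$.
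\end{theorem}

\begin{proof}
Fix a $K$-computable enumeration of $X''$, and let $M(e)$ be the first stage at which it is correct below $e$. Let $\rho_e(i)=1$ if $i<M(e)$, and $\rho_e(i)=0$ otherwise. These functions are uniformly $X''$-computable. Let $g_e$ and $d_e$ be associated with them as in Section~\ref{sec:add}. For $s>0$ put
\[
c(s)=\bigl(\ell^*(s)\bmod2,\ d_{\lambda(s)}(s)\bigr),
\]
and choose $c(0)$ arbitrarily. Let $H$ be infinite and apart, with $\FS^{=4}(H)$ monochromatic.

We first show that $H$ is regular. Choose an infinite $H_0\subseteq H$ on which $\ell$ and $\ell^*$ both have constant parity. Given $a\prec b$ in $H$, take $u,v\in H_0$ with $b\ll u\ll v$. By \eqref{eq:count},
\[
\ell^*(a+b+u+v)=\ell(a+b)+\ell(u)+2+\ell^*(v).
\]
So the parity of $\ell(a+b)$ is the same for all $a\prec b$ in $H$. Taking $a\ll b$ in $H_0$ shows that it is odd. For any $a\in H$, taking $b\in H_0$ with $a\ll b$ now shows that $\ell(a)\equiv\ell(b)\pmod2$. Thus $\ell$ has constant parity on $H$. Since $\ell(a+b)$ is odd for all $a\prec b$ in $H$, every junction is long. Hence $H$ is regular, and $X\oplus H$ computes $K$.

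Fix $a\in H$, let $e=\lambda(a)$, and let $a^+$ be the next element of $H$. For $a\prec b\prec u\prec v$ in $H$, Lemma~\ref{lem:add} gives
\[
d_e(a+b+u+v)=d_e(a+b)+d_e(u+v)+g_e(\mu(b),\lambda(u)).
\]
The left-hand side is constant. Comparing two choices of $b$, with the same sufficiently large $u$ and $v$, we find that $d_e(a+b)+\rho_e(\mu(b))$ is independent of $b$. Therefore
\begin{equation}\label{eq:detect}
d_e(a+b)\neq d_e(a+a^+)\quad\Longleftrightarrow\quad\mu(a^+)<M(e)\leq\mu(b).
\end{equation}

We claim that $X\oplus H$ enumerates a set of pairs $(e,t)$, all satisfying $M(e)\leq t$, in which $e$ is unbounded. If $M(\lambda(a))\leq\mu(a^+)$ for all but finitely many $a\in H$, enumerate the pairs $(\lambda(a),\mu(a^+))$, omitting the exceptions. Otherwise enumerate the pairs $(\lambda(a),\mu(b))$ for which the left-hand side of \eqref{eq:detect} holds; in this case infinitely many $a$ occur. This proves the claim.

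Each such pair allows $K$ to compute $X''\res e$. Hence $X''\leq_{\mathrm T}X\oplus H$. The last assertion of the theorem follows because a solution to $\HT_4$ computes an apart solution.
\end{proof}

The first assertion is optimal in the number of terms and in the number of jumps. Indeed, $\HT^{=n}_k[\ap]\leq_\sW\RT^n_k$ (see \cite{CKLZ}), and for $n\geq2$ every computable instance of $\RT^n_k$ has a solution $H$ with $H''\leq_{\mathrm T}\emptyset^{(n)}$ \cite{CJS}. So sums of exactly three terms cannot code $\emptyset''$, and sums of exactly four terms cannot code $\emptyset'''$.

We turn to the arithmetical hierarchy. The next lemma says that values of $\emptyset''$-computable functions can be read computably from suitable sums.

\begin{lemma}\label{lem:read}
Let $\rho_0,\dots,\rho_r:\Nat\to2$ be $\emptyset''$-computable, with associated computable colourings $d_0,\dots,d_r$. For every infinite apart $B$ and every $t$ there are $w\in\FS(B)$ and $i>t$ such that $\lambda(w)>t$ and $d_x(w)=\rho_x(i)$ for all $x\leq r$.
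\end{lemma}

\begin{proof}
Take a regular subset of $\{b\in B:\lambda(b)>t\}$ and add its elements in disjoint consecutive pairs. This gives $u_0\ll u_1\ll\cdots$ with every $\ell(u_j)$ odd. Infinitely many $u_j$ have the same vector $(d_x(u_j))_{x\leq r}$. Among them choose $u$, and then $v\succ u$ so large that $g_x(\mu(u),\lambda(v))=\rho_x(\mu(u))$ for all $x\leq r$. By Lemma~\ref{lem:add}, $w=u+v$ and $i=\mu(u)$ are as required.
\end{proof}

The following proof combines this lemma with two known devices. One is Jockusch's diagonalization against $\Sigma^0_2$ sets \cite{Joc}, here relativized to $\emptyset''$. The other, used by Liao \cite{Liao}, is to colour $w$ differently from $a+w$, where $a$ is a guess at an element of the solution computed from $w$.

\begin{theorem}\label{thm:sigma}
There is a computable $c:\Nat\to2$ such that $\FS(H)$ is not monochromatic for any infinite $\Sigma^0_4$ set $H$.
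\end{theorem}

\begin{proof}
We first define a $\emptyset''$-computable function $R$, with $\mu(R(n,i))=n$ for all $n$ and $i$, having the following property.
\begin{itemize}
\item[$(\dagger)$] For each infinite $\Sigma^0_4$ set $H\subseteq\Nat^+$ there is $t$ such that, for every $i>t$, some $n\leq t$ satisfies $R(n,i)\in H$.
\end{itemize}
List the $\Sigma^0_4$ subsets of $\Nat^+$ as $S_e=\{a>0:\exists y\forall z\,Q(e,a,y,z)\}$, with $Q\leq_{\mathrm T}\emptyset''$. To form a set $A_{e,i}$, go through the pairs with $a>0$ and code $\langle a,y\rangle<i$ in increasing order. Select $a$ if $Q(e,a,y,z)$ holds for all $z\leq i$ and no number already selected has the same value of $\mu$. Stop if $e+1$ numbers have been selected. If $S_e$ is infinite, then for all large $i$ the set $A_{e,i}$ is one fixed $(e+1)$-element subset of $S_e$.

For $e=0,\dots,i$ in turn, if $|A_{e,i}|=e+1$, take the least $a\in A_{e,i}$ for which $R(\mu(a),i)$ is still undefined, and set $R(\mu(a),i)=a$. Such an $a$ exists because at most $e$ values have been assigned. Let all remaining values be $R(n,i)=2^n$. Then $(\dagger)$ holds.

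For $r<n$, let $\rho_{n,r}(i)$ be the binary digit of $R(n,i)$ in position $r$, and let $d_{n,r}$ be the associated computable colouring. Define the computable function
\[
R^*(n,w)=\{n\}\cup\{r<n:d_{n,r}(w)=1\},
\]
whose value is read as a positive integer. For $n<\lambda(w)$ define $\delta(n,w)\in\{0,1\}$ by recursion on $n$: with $a=R^*(n,w)$, let
\[
\delta(n,w)=1+\sum_{r\in a,\ r<n}\delta\bigl(r,(a+w)\cap(r,\infty)\bigr).
\]
Finally, let $c(0)=0$ and, for $s>0$,
\[
c(s)=\sum_{r\in s,\ r<\mu(s)}\delta\bigl(r,s\cap(r,\infty)\bigr).
\]
Then $c$ is computable, and the definition of $\delta$ ensures that
\begin{equation}\label{eq:flip}
c(R^*(n,w)+w)=c(w)+1\qquad\text{whenever }n<\lambda(w).
\end{equation}

Let $H\subseteq\Nat^+$ be an infinite $\Sigma^0_4$ set and take $t$ as in $(\dagger)$. Choose an infinite apart $B$ with $\FS(B)\subseteq\FS(\{h\in H:\mu(h)>t\})$. By Lemma~\ref{lem:read} there are $w\in\FS(B)$ with $\lambda(w)>t$, and $i>t$, such that $R^*(n,w)=R(n,i)$ for all $n\leq t$. For one such $n$, the number $a=R^*(n,w)$ belongs to $H$. As $\mu(a)\leq t$, both $w$ and $a+w$ belong to $\FS(H)$. By \eqref{eq:flip} they have different colours.
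\end{proof}

\section{Conclusion and open questions}

For sums of two, three or four terms with apartness, the Regressive Hindman's Theorem has exactly the uniform strength of the corresponding Regressive Ramsey's Theorem. The natural general statement is the following, which we have been unable to prove or refute.

\begin{question}
Is $\rHT^{=n}[\ap]\equiv_\W\PA^{(n-1)}$ for every $n\geq5$?
\end{question}

For these $n$, our results place the principle between $\PA^{(3)}$ and $\PA^{(n-1)}$. A positive answer would show that $\rHT$ is unprovable in $\ACA_0$, since no fixed number of jumps would suffice to solve its computable instances. The obstacle to iterating Lemma~\ref{lem:add} is observation $(*)$. An approximation to $X'$ stays correct on an initial segment once it has become correct there, and $X$-computable approximations to $X''$ lack this property.

\begin{question}
Is there a computable instance of $\HT$ all of whose solutions compute $\emptyset'''$? Can $\emptyset''$ be coded with two colours?
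\end{question}

\end{document}
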